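\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Virial identities and the quintic Schr\"odinger equation outside non-convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global well-posedness and scattering for the defocusing quintic Schr\"odinger equation, for all data of finite energy, outside any smooth star-shaped obstacle in $\R^3$. Outside a non-trapping obstacle with no tangency of infinite order, we prove global well-posedness and show that scattering is equivalent to local decay.
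\end{abstract}

\section{Introduction}

The Euclidean theory of the nonlinear Schr\"odinger equation is built on the dispersive estimate. Outside an obstacle this estimate cannot be expected, since a concave piece of the boundary acts as a mirror. What remains is local smoothing \cite{BGT} and whatever can be obtained by integrating by parts. Planchon and Vega \cite{PV} showed that this is a great deal. Their bilinear virial identities give global well-posedness for all defocusing powers $p<5$ outside a non-trapping obstacle in $\R^3$, and scattering for $p=3$ outside a star-shaped one. Ivanovici and Planchon \cite{IP} extended scattering to $3\le p<5$. They also solved the energy critical equation $p=5$ locally in time, and globally for small data; Blair, Smith and Sogge \cite{BSS} gave a second proof through an $L^4_tL^\infty_x$ estimate.

For large data and $p=5$, the Euclidean problem was solved in \cite{CKSTT}, and small perturbations of the flat metric in \cite{Jao}. Killip, Visan and Zhang \cite{KVZ} treated the exterior of a \emph{strictly convex} obstacle. They rely on the full range of Strichartz estimates \cite{Iv} and on a parametrix which follows a concentrated wave through its reflection. They also single out the main danger: a wave which has dispersed could be refocused, become nonlinear again, and repeat this forever. To our knowledge, no large data result is known for non-convex obstacles, even on bounded time intervals. For the critical wave equation, see the recent work of Lafontaine and Laurent \cite{LL}, where reconcentration of rays is excluded by assumption.

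Here we remove convexity, and we construct no parametrix.
\begin{itemize}
\item Outside any smooth star-shaped obstacle, all finite energy solutions of the quintic equation are global and scatter. This contains the theorem of \cite{KVZ}.
\item Outside a non-trapping obstacle of finite type (for instance an analytic one), they are global, and they scatter as soon as they decay locally.
\item Outside a strictly star-shaped obstacle, scattering in $H^1_0$ holds in the whole range $7/3\le p\le5$.
\end{itemize}
Two observations drive the proofs. First, a Galilean vector field tangent to the boundary shows that a wave cannot refocus before it has travelled a macroscopic distance. Second, each such trip near the obstacle costs a definite amount of local smoothing, and a virial identity bounds the total cost. For obstacles of finite type, refocusing is excluded altogether: the frequencies of a Schr\"odinger wave travel at different speeds, while the lengths of the rays between two points form a null set.

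The rest of the argument adapts known ideas. Induction on energy is due to Bourgain \cite{Bo}. Frequency localization of minimal solutions, and the use of truncated virial and mass identities, come from \cite{CKSTT}. Our control of low frequencies is a variant of Dodson's long time Strichartz estimates \cite{Do}, see also \cite{KV2}. The use of concentrating profiles goes back to \cite{BG}, and that of extinction lemmas is as in \cite{IoP,KVZ}. The Euclidean theorem of \cite{CKSTT} is used as a black box.

\section{Main results}
\subsection{The quintic equation}

Let $\Theta\subset\R^3$ be the closure of a nonempty bounded open set with smooth boundary, such that $\Omega=\R^3\setminus\Theta$ is connected. Let $\Delta$ be the Dirichlet Laplacian, and $\n$ the unit normal pointing into $\Omega$. We always assume that $\Theta$ is non-trapping: every generalized geodesic leaves every compact set. We call $\Theta$
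\begin{itemize}
\item \emph{star-shaped} if $x\cdot\n\ge0$ on $\partial\Omega$ for some choice of origin (this implies non-trapping, as $(|x|^2)''\ge2$ along rays);
\item \emph{of finite type} if no straight line is tangent to $\partial\Omega$ to infinite order.
\end{itemize}
We consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^{p-1}u,\qquad u_{|\partial\Omega}=0,\qquad u_{|t=0}=u_0 .
\end{equation}
For $p=5$ we set
$$F(u)=|u|^4u,\qquad E(u)=\int_\Omega\tfrac12|\nabla u|^2+\tfrac16|u|^6,\qquad S(u;I)=\int_I\|u(t)\|_{L^\infty}^4\,dt .$$
A solution is a function in $C(I;\dot H^1_0(\Omega))$ which satisfies Duhamel's formula and has finite $S$ on compact subintervals. It \emph{scatters} at $\pm\infty$ if $e^{-it\Delta}u(t)$ converges in $\dot H^1_0$.

\begin{theorem}\label{t1}
Let $\Theta$ be star-shaped and $p=5$. For every $u_0\in\dot H^1_0(\Omega)$, equation \eqref{nls} has a unique global solution, and
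$$S(u;\R)+\|u\|_{L^{10}(\R\times\Omega)}\le C(\Omega,E(u_0)).$$
This solution scatters at $\pm\infty$. If $u_0\in H^1_0(\Omega)$, the convergence holds in $H^1_0(\Omega)$.
\end{theorem}

\begin{theorem}\label{t2}
Let $\Theta$ be non-trapping and of finite type, and $p=5$. For every $u_0\in\dot H^1_0(\Omega)$, equation \eqref{nls} has a unique global solution, and $S(u;I)\le C(\Omega,E(u_0))(1+|I|)$. This solution scatters at $+\infty$ if and only if $u(t)\to0$ in $L^2_{loc}(\overline\Omega)$ as $t\to+\infty$.
\end{theorem}

\begin{rem}
One would like scattering outside every non-trapping obstacle. We do not prove this, and the analogous conjecture for waves is also open \cite{LL}. For obstacles of finite type, Theorem \ref{t2} shows that local decay is the only missing ingredient. Theorem \ref{t1} needs no assumption on tangencies.
\end{rem}

\subsection{The linear equation}

A \emph{frame} is a sequence $(h_n,x_n)\in(0,\infty)\times\Omega$ such that $\Omega_n=h_n^{-1}(\Omega-x_n)$ converges to a set $\D$ which is $\R^3$, $\R^3$ minus a point, or a half-space. Convergence means that compact subsets of $\D$ eventually lie in $\Omega_n$, and compact subsets of $\R^3\setminus\overline\D$ eventually lie outside. Any sequence with $h_n+h_n^{-1}+|x_n|\to\infty$ has a subsequence which is a frame. The next result is our substitute for dispersion.

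\begin{theorem}\label{t3}
Let $(h_n,x_n)$ be a frame, $f\in C_0^\infty(\D)$, $f_n=h_n^{-3/2}f((\cdot-x_n)/h_n)$, and $|t_n|/h_n^2\to\infty$. Then
$$h_n^{3/2}\|e^{it_n\Delta}f_n\|_{L^\infty}\to0$$
in each of the following cases:
\begin{itemize}
\item[(a)] $h_n+|x_n|\to\infty$;
\item[(b)] $t_n/h_n\to0$;
\item[(c)] $h_n\to0$, $\Theta$ is of finite type, and $f=\Delta\psi$ with $\psi\in C_0^\infty(\D)$.
\end{itemize}
\end{theorem}

\section{Applications}

Theorem \ref{t1} is the upper endpoint of the scattering theory of \cite{PV,IP}. The powers below the cubic one can be reached too, down to the mass critical endpoint. We assume $x\cdot\n>0$ in order to quote the a priori bounds of \cite{PV} as they stand.

\begin{theorem}\label{t4}
Assume $x\cdot\n>0$ on $\partial\Omega$, and let $7/3\le p\le5$. For every $u_0\in H^1_0(\Omega)$, the solution of \eqref{nls} is global and scatters in $H^1_0(\Omega)$.
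\end{theorem}

The range $3\le p<5$ is due to \cite{PV,IP}. The range $7/3\le p<3$ is treated in Section \ref{sub}; until then, $p=5$.

\section{Proofs and further developments}
\subsection{Linear estimates and Cauchy theory}\label{prelim}

Functions on $\Omega$ are extended by zero. We write $\|\cdot\|_r$ for the $L^r$ norm, $L^qL^r$ for space-time norms, and $K$ for the intersection of $\Omega$ with a large ball. Let $A=\sqrt{-\Delta}$, and let $L,M,N$ range over $2^{\mathbb Z}$. Fix an even $\varphi\in C_0^\infty(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $\R_+$. Set $P_{\le N}=\varphi(A/N)$, $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$.

We use three known facts. The first is Bernstein's inequality \cite{IMT}: for even $\theta\in C_0^\infty(\R)$,
$$\|\theta(A/N)f\|_r\lesssim N^{3/q-3/r}\|f\|_q,\qquad 1\le q\le r\le\infty .$$
The second is \cite[Propositions 2.7 and 2.10]{BGT}, see also \cite{PV}. If $\chi\in C_0^\infty(\R^3)$ equals $1$ near $\Theta$, $0\le s\le1$, $q>2$ and $2/q+3/r=3/2$, then
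\begin{equation}\label{bgt}
\|\chi e^{it\Delta}f\|_{L^2(\R;H^{s+1/2})}+\|(1-\chi)e^{it\Delta}f\|_{L^q(\R;W^{s,r})}\lesssim\|(1+A)^sf\|_2 .
\end{equation}
The third is \cite[Theorem 1.1]{BSS}. If $q>2$, $r<\infty$ and $1/q+1/r\le1/2$, then
\begin{equation}\label{bss}
\|e^{it\Delta}f\|_{L^q(\R;L^r)}\lesssim\|(1+A)^{3/2-2/q-3/r}f\|_2 .
\end{equation}

For $N\le1$, \eqref{bgt} with $s=1$ and the conservation of the $H^1$ norm show that $P_Ne^{it\Delta}$ maps $L^2$ to $L^3L^{18/5}$. Hence it maps $L^2$ to $L^3L^6$ with norm $O(N^{1/3})$. By \eqref{bss} this also holds for $N\ge1$. Now let $(i\partial_t+\Delta)u=G$ on $I\ni t_0$, and put $c_N=\|\nabla P_Nu(t_0)\|_2+\|\nabla P_NG\|_{L^1L^2}$. Interpolation and Bernstein's inequality give
\begin{equation}\label{str}
\|P_Nu\|_{L^qL^r}\lesssim N^{\frac12-\frac2q-\frac3r}c_N,\qquad 3\le q\le\infty,\quad \tfrac1q+\tfrac1r\le\tfrac12 .
\end{equation}
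Expand $(\sum_N\|P_Nu\|_\infty)^4$, and put the lowest frequency in $L^\infty_t$ and the other three in $L^3_t$. We get
\begin{equation}\label{l4}
S(u;I)\lesssim\sum_{N_1\le\dots\le N_4}\frac{N_1^{1/2}\,c_{N_1}c_{N_2}c_{N_3}c_{N_4}}{(N_2N_3N_4)^{1/6}}\lesssim\sum_Nc_N^4\lesssim\big(\|\nabla u(t_0)\|_2+\|\nabla G\|_{L^1L^2}\big)^4 .
\end{equation}
With $\mu=\|u\|_\infty+\|v\|_\infty$, we also have
\begin{equation}\label{lip}
\|\nabla(F(u)-F(v))\|_2\lesssim\mu^4\|\nabla(u-v)\|_2+\mu^3\|u-v\|_\infty\|\nabla v\|_2 .
\end{equation}
As in \cite{BSS}, \eqref{l4} and \eqref{lip} give local well-posedness by contraction, and a global bound on $S$ for small energy. They also show that a solution can be continued as long as $S$ is finite, and that it scatters if $S$ is finite on a half-line. Applying them successively on intervals where $S$ is small gives the usual stability lemma.

\begin{lemma}\label{stab}
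Given $B$ and $\Lambda$, there are $\delta_0,C>0$ with the following property. Let $(i\partial_t+\Delta)\tilde u=F(\tilde u)+G$ on $I\ni t_0$, with $\|\nabla\tilde u\|_{L^\infty L^2}\le B$ and $S(\tilde u;I)\le\Lambda$. Assume $\|\nabla(u_0-\tilde u(t_0))\|_2+\|\nabla G\|_{L^1L^2}\le\delta\le\delta_0$. Then the solution with $u(t_0)=u_0$ exists on $I$, and $\|\nabla(u-\tilde u)\|_{L^\infty L^2}+\|u-\tilde u\|_{L^4L^\infty}\le C\delta$.
\end{lemma}

Since $\|F(u)\|_{H^k}\lesssim\|u\|_\infty^4\|u\|_{H^k}$ for $k=0,1,2$, these regularities persist as long as $S$ is finite. By density and Lemma \ref{stab}, the energy is conserved, and it suffices to bound $S$ for solutions in $C(I;H^2\cap H^1_0)$ with $I$ compact. \emph{From now on all solutions are of this kind.} The $L^{10}$ bound will follow from $\|u\|_{10}^{10}\le\|u\|_\infty^4\|u\|_6^6$.

To follow the distribution of energy among frequencies, we need a little more than one derivative.

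\begin{lemma}\label{equiv}
For $f\in H^2\cap H^1_0(\Omega)$ one has $\|A^{5/4}f\|_2\simeq\|f\|_{\dot H^{5/4}(\R^3)}$. Consequently
$$\|\nabla f\|_{12/5}\lesssim\|A^{5/4}f\|_2,\qquad\|A^{5/4}F(f)\|_2\lesssim\|f\|_\infty^4\|A^{5/4}f\|_2 .$$
\end{lemma}

\begin{proof}
Let $g=P_Nf$, and let $Q_M$ be the Littlewood--Paley projections of $\R^3$. We have $\|\partial_\n g\|_{L^2(\partial\Omega)}\lesssim N^{3/2}\|g\|_2$. For $N\ge1$ this is the trace inequality, and for $N\le1$ it follows from $\|g\|_{H^2(K)}\lesssim\|\Delta g\|_2+\|g\|_\infty$. Moreover $\Delta_{\R^3}g=1_\Omega\Delta g+\partial_\n g\,dS$, and $Q_M$ maps $L^2(\R^3)$ to $L^2(\partial\Omega)$ with norm $O(M^{1/2})$. Thus $\|Q_Mg\|_2\lesssim\min(1,(N/M)^{3/2})\|g\|_2$. By Schur's test, $\|f\|_{\dot H^s(\R^3)}\lesssim\|A^sf\|_2$ for $0<s<3/2$. Conversely,
$$\|A^{5/4}f\|_2^2=\la\nabla f,\nabla A^{1/2}f\ra\le\|f\|_{\dot H^{5/4}(\R^3)}\|A^{1/2}f\|_{\dot H^{3/4}(\R^3)}\lesssim\|f\|_{\dot H^{5/4}(\R^3)}\|A^{5/4}f\|_2 .$$
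The consequences are Sobolev's inequality and the product rule for $\dot H^{5/4}\cap L^\infty$ in $\R^3$.
\end{proof}

Define the frequency envelope $\kappa_N(f)=\|\min(N,N^{-1/4}A^{5/4})f\|_2$. It is invariant under the linear flow, it dominates $\|\nabla P_Nf\|_2$ up to a constant, and
\begin{equation}\label{kap}
\kappa_N(f)\simeq N\|P_{>N}f\|_2+N^{-1/4}\|A^{5/4}P_{\le N}f\|_2,\qquad\sum_N\kappa_N(f)^2\simeq\|\nabla f\|_2^2 .
\end{equation}
With $v=P_{\le N}u$, Lemma \ref{equiv} gives
$$\kappa_N(F(u))\le N\|F(u)-F(v)\|_2+N^{-1/4}\|A^{5/4}F(v)\|_2\lesssim\|u\|_\infty^4\,\kappa_N(u).$$
By Gronwall's lemma, a solution with $S(u;I)\le\Lambda$ satisfies, for every $t_0\in I$,
\begin{equation}\label{env}
\sup_{t\in I}\kappa_N(u(t))+\int_I\kappa_N(F(u))\,dt\le C(\Lambda)\,\kappa_N(u(t_0)).
\end{equation}

Finally, let $g\in H^1_0$ with $\Delta g\in L^\infty$. Kato's inequality gives $\Delta|g|\ge-\|\Delta g\|_\infty$ on $\R^3$, so that
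\begin{equation}\label{mean}
|g(x)|\le\frac1{|B(x,r)|}\int_{B(x,r)}|g|+r^2\|\Delta g\|_\infty .
\end{equation}

\subsection{Extinction of concentrated waves}

We first record that, in any frame and for $\psi\in C_0^\infty(\D)$,
\begin{equation}\label{conv}
e^{it\Delta_{\Omega_n}}\psi\to e^{it\Delta_\D}\psi\quad\text{in }H^1(\R^3),\text{ locally uniformly in }t .
\end{equation}
Indeed, the left side and its time derivative are bounded in $H^1(\R^3)$. Any weak limit takes values in $H^1_0(\D)$ and solves the equation in $\D$, so it equals the right side. The convergence is strong because the norms are conserved. As a point has zero capacity, $\Delta_\D$ is the free Laplacian unless $\D$ is a half-space.

We now prove Theorem \ref{t3}. We extract subsequences freely, write $h=h_n$, and assume $t_n>0$ by conjugation. Let $g(t)=e^{it\Delta}f_n$, pick any $y_n\in\Omega$, and set $V_n(z)=h^{3/2}g(t_n,y_n+hz)$. We have $\|A^kg\|_2\lesssim h^{-k}$ for all $k$, hence $\|\Delta g\|_\infty\lesssim h^{-7/2}$. So $V_n$ converges weakly in $H^1(\R^3)$ to some $V$. By Rellich's theorem and \eqref{mean}, $V=0$ implies $V_n(0)\to0$. It therefore suffices to prove that $V=0$.

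\medskip\noindent\emph{Case (a).} The claim is stable under $L^2$ approximation of $f$, so we may take $\hat f\in C_0^\infty(\R^3)$ instead, and restrict $f_n$ to $\Omega$. Let $\Phi=e^{it\Delta_{\R^3}}f_n$. Then $(1-\chi)\Phi$ solves the Dirichlet problem with source $-[\Delta,\chi]\Phi$. By the dual of \eqref{bgt},
$$\sup_t\|g(t)-(1-\chi)\Phi(t)\|_2\lesssim\|\chi f_n\|_2+\|\Phi\|_{L^2(\R;H^{1/2}(K))},$$
and $\|\chi f_n\|_2\to0$. We have $|\Phi|+h|\nabla\Phi|\lesssim h^{-3/2}\la t/h^2\ra^{-3/2}$. If $h\to\infty$, the square of the last norm is therefore $O(1/h)$. If $h\lesssim1$ and $r=|x_n|\to\infty$, non-stationary phase gives $|\Phi|+h|\nabla\Phi|\lesssim h^{-3/2}(h/r)^{3/2}$ on $K$ for $|t|\le chr$. The square of the last norm is then at most a constant times
$$h^{-4}\Big(hr\,(h/r)^3+\int_{chr}^\infty(h^2/t)^3\,dt\Big)\lesssim r^{-2}.$$
Since $h^{3/2}\|\Phi(t_n)\|_\infty\to0$, we get $V=0$.

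\medskip\noindent\emph{Case (b).} Put $\ell=t_n/h$, so that $h\ll\ell\ll1$. Choose a smooth real function $\zeta$, with bounded derivatives of all positive orders, such that
$$\partial_\n\zeta=0\text{ on }\partial\Omega,\qquad\nabla\zeta(y_n)\to e\ne0 .$$
If $|y_n|\to\infty$, take $(1-\chi)x_1$. If $y_n\to y\in\Omega$, take $\zeta\in C_0^\infty(\Omega)$. If $y_n\to y\in\partial\Omega$, take a function on $\partial\Omega$ which is not critical at $y$, extend it constantly along the normals, and cut it off. Consider the operator
$$J=\zeta-\zeta(x_n)+2it\,\nabla\zeta\cdot\nabla .$$
As $\nabla\zeta$ is tangent to the boundary, $Jg$ satisfies the Dirichlet condition. Moreover
$$(i\partial_t+\Delta)Jg=g\,\Delta\zeta+2it\,[\Delta,\nabla\zeta\cdot\nabla]g ,$$
and the right side is $O(1+th^{-2})$ in $L^2$. Hence $\|Jg(t_n)\|_2\lesssim h+t_n+t_n^2h^{-2}=o(\ell)$. Divide by $\ell$ and rescale around $y_n$. With $\gamma_n=(\zeta(y_n)-\zeta(x_n))/\ell$, we find
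$$\gamma_nV_n+2i\,e\cdot\nabla V_n\to0\quad\text{in }L^2_{loc}(\R^3).$$
If $|\gamma_n|\to\infty$, then $V=0$. If $\gamma_n\to\gamma$, then $\hat V\in L^2$ is supported in a plane, and again $V=0$.

\medskip\noindent\emph{Case (c).} We may assume that $(h,y_n)$ is a frame, with limit $\D'$. Let $q\in C_0^\infty(\D')$ and $q_n=h^{-3/2}q((\cdot-y_n)/h)$. We must show that $\la e^{it_n\Delta}f_n,q_n\ra\to0$. This follows from (a) if $|x_n|\to\infty$, and from (a) applied to $q_n$ if $|y_n|\to\infty$. By (b), we are left with
$$x_n\to x,\qquad y_n\to y,\qquad\ell_n=t_n/h\to\ell\in(0,\infty].$$

Assume first $\ell=\infty$. Let $X=(1-\chi)x\cdot\nabla$, so that $[\Delta,X]=2\Delta+Y$, where $Y$ is of order two with compactly supported coefficients. Let $\alpha(t)=e^{it\Delta}\big(h^{-3/2}\psi((\cdot-x_n)/h)\big)$, so that $g=h^2\Delta\alpha$, and let $\beta(t)=e^{i(t-t_n)\Delta}q_n$. Then
$$i\partial_t\la X\alpha,\beta\ra=2\la\Delta\alpha,\beta\ra+\la Y\alpha,\beta\ra ,$$
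and $\la\Delta\alpha,\beta\ra$ does not depend on $t$. At $t=0$ and $t=t_n$ we have $\la X\alpha,\beta\ra=O(1/h)$. By \eqref{bgt},
$$\int|\la Y\alpha,\beta\ra|\,dt\lesssim\|\alpha\|_{L^2H^1(K)}\|\beta\|_{L^2H^1(K)}\lesssim1/h .$$
Thus $|\la g(t_n),q_n\ra|\lesssim h/t_n\to0$.

Now assume $\ell<\infty$. Let $\mathcal L\subset(0,\infty)$ be the set of lengths of generalized geodesics from $x$ to $y$. We use the following facts from \cite{MS}, see \cite[\S\S24.3 and 24.5]{Ho}.
\begin{itemize}
\item Limits of generalized geodesics are generalized geodesics. In particular $\mathcal L$ is closed in $(0,\infty)$.
\item Singularities of Dirichlet waves propagate along generalized geodesics. By the closed graph theorem, if $\Sigma\subset(0,\infty)\setminus\mathcal L$ is compact, there are neighbourhoods $O_x,O_y$ of $x,y$ such that $1_{O_y}\cos(sA)1_{O_x}:L^2\to L^\infty$ is bounded uniformly for $s\in\Sigma$.
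\item In finite type, a generalized geodesic of finite length consists of finitely many segments and geodesic arcs of $\partial\Omega$. The tangential velocity is continuous at the junctions.
\end{itemize}
By the last point, after subdividing the arcs, each element of $\mathcal L$ is a critical value of a function $\sum_{i=0}^kd_i(z_i,z_{i+1})$ of $(z_1,\dots,z_k)\in(\partial\Omega)^k$. Here $z_0=x$, $z_{k+1}=y$, and each $d_i$ is the Euclidean distance or the distance in $\partial\Omega$, restricted to the open set where it is smooth. There are countably many such functions. By Sard's theorem, $\mathcal L$ has measure zero.

By \eqref{conv}, the spectral measure of $f_n$ for $hA$ converges weakly to that of $f$ for $\sqrt{-\Delta_\D}$, which is absolutely continuous. So, up to an arbitrarily small error in $L^2$, we may replace $f_n$ by $\theta(hA)f_n$, where $\theta\in C_0^\infty(0,\infty)$ and $2\ell\operatorname{supp}\theta$ does not meet $\mathcal L$. Write
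$$e^{it_n\Delta}\theta(hA)=\int_\R k_n(s)\cos(sA)\,ds,\qquad k_n(s)=\frac1{2\pi h}\int_\R e^{i(s\mu-\ell_n\mu^2)/h}\theta(|\mu|)\,d\mu .$$
Let $\Sigma\subset(0,\infty)\setminus\mathcal L$ be a compact neighbourhood of $2\ell\operatorname{supp}\theta$. For $|s|\notin\Sigma$, two integrations by parts give $|k_n(s)|\lesssim h\la s\ra^{-2}$. For $|s|\in\Sigma$, we have $|k_n(s)|\lesssim1/h$ and $|\la\cos(sA)f_n,q_n\ra|\lesssim\|q_n\|_1\lesssim h^{3/2}$. Therefore $\la e^{it_n\Delta}\theta(hA)f_n,q_n\ra=O(h^{1/2})$. Theorem \ref{t3} is proved.

\subsection{Solutions living at one frequency}

We write $o_R(1)$ for a quantity whose upper limit as $n\to\infty$ tends to $0$ as $R\to\infty$. A sequence of solutions $u_n$ on intervals $I_n$ is \emph{localized at} $\nu_n\in2^{\mathbb Z}$ if $E(u_n)$ and $S(u_n;I_n)$ are bounded and, for some $t_n\in I_n$,
$$\sum_{N\notin[\nu_n/R,R\nu_n]}\kappa_N(u_n(t_n))^2=o_R(1).$$
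By \eqref{env}, this then holds uniformly on $I_n$. Put $h=1/\nu_n$, $\Pi=P_{\le R\nu_n}-P_{\le\nu_n/R}$ and $b=\Pi u_n$. From \eqref{l4}, \eqref{lip} and \eqref{env},
\begin{equation}\label{tail}
\begin{aligned}
&\|\nabla(u_n-b)\|_{L^\infty L^2}+\|u_n-b\|_{L^4L^\infty}=o_R(1),\\
&\|\nabla(F(u_n)-F(b))\|_{L^1L^2}+\|\nabla(1-\Pi)F(u_n)\|_{L^1L^2}=o_R(1).
\end{aligned}
\end{equation}
From \eqref{str}, Bernstein's inequality and the bound $\|F(u_n)\|_{6/5}\lesssim1$,
\begin{equation}\label{band}
h^{\frac12}\|b\|_{L^\infty_{t,x}}+h^{\frac52}\big(\|\Delta b\|_{L^\infty_{t,x}}+\|\partial_tb\|_{L^\infty_{t,x}}\big)+h^{-\frac16}\|b\|_{L^3L^\infty}+h^{-\frac12}\|b\|_{L^5_{t,x}}\le C_R .
\end{equation}

\begin{proposition}\label{one}
For every $E$ there is $\Lambda_0(E)$ with the following property. If $u_n$ is localized at $\nu_n$ and $E(u_n)\le E$, then $\limsup S(u_n;I_n)<\Lambda_0(E)$ in each of the following cases:
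\begin{itemize}
\item[(A)] $\sup_{t\in I_n}\|\nabla u_n(t)\|_{L^2(K)}\to0$ for every $K$;
\item[(B)] $\nu_n|I_n|\to0$;
\item[(C)] $\nu_n\to\infty$ and $\Theta$ is of finite type.
\end{itemize}
\end{proposition}

The point is that $\Lambda_0$ does not depend on the bound for $S$ which is assumed in the definition of a localized sequence.

\begin{proof}
Pass to a subsequence along which $S$ tends to its upper limit. If $|I_n|/h^2\to0$, this limit is $0$ by \eqref{tail} and \eqref{band}. So we assume $|I_n|\gtrsim h^2$. In case (B) this forces $h\to0$.

\emph{Step 1: finitely many profiles.} Fix $R$ such that $\|u_n-b\|_{L^4L^\infty}\le1$ for large $n$. By \eqref{band}, we can then fix $\eps>0$ such that the restriction of $b$ to $\{h^{1/2}|b|\le\eps\}$ has $L^4L^\infty$ norm at most $1$. Let $(t_0,x_0)$ be a point where $h^{1/2}|b|>\eps$. By \eqref{mean} and \eqref{band}, the integral of $h^{-5/2}|b|^5$ over the cylinder $\{|t-t_0|\le h^2,\ |x-x_0|\le h\}$ is bounded below. So there are only boundedly many disjoint such cylinders. After extraction and regrouping, the set $\{h^{1/2}|b|>\eps\}$ is covered by cylinders $\{|t-t_n^j|\le T_0h^2,\ |x-x_n^j|\le T_0h\}$, $1\le j\le j_0$, where $(t^j_n,x^j_n)\in I_n\times\Omega$ and
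$$|t_n^j-t_n^k|/h^2+|x_n^j-x_n^k|/h\to\infty\qquad(j\ne k).$$

The functions $h^{1/2}u_n(t_n^j+h^2t,x_n^j+hx)$ are bounded in $L^\infty\dot H^1(\R^3)\cap L^4L^\infty$. By \eqref{tail} and \eqref{band}, they are equicontinuous in time with values in $L^2_{loc}$. So we may assume that they converge to some $U^j$, in $L^2_{loc}$ and weakly in $\dot H^1$, locally uniformly in time. The limit is defined on an interval with left endpoint $\tau^j\in[-\infty,0]$. Apply \eqref{mean} to $b$ with radius $rh$. On the $j$-th cylinder this gives
$$h^{1/2}|b(t,x)|\le\|U^j((t-t_n^j)/h^2)\|_\infty+h^{1/2}\|(u_n-b)(t)\|_\infty+C_Rr^2+o(1).$$
Letting $n\to\infty$ and then $r\to0$, we obtain
\begin{equation}\label{sum}
\lim S(u_n;I_n)^{1/4}\le3+\Big(\sum_jS(U^j)\Big)^{1/4}.
\end{equation}

In case (A), if $h+|x_n^j|$ is bounded, then $U^j=0$, because $\|u\|_{L^6(K)}\lesssim\|\nabla u\|_{L^2(K)}$. We discard these indices. For the remaining ones, we may assume that $(h,x_n^j)$ is a frame, with limit $\D^j$. Then $U^j$ takes values in $\dot H^1_0(\D^j)$ and solves the quintic equation in $\D^j$. Hence it solves it in $\R^3$, after odd reflection if $\D^j$ is a half-space. Since $\nabla F(U^j)\in L^1L^2$, it is a strong solution, and the limit
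$$U^j_-=\lim_{t\to\tau^j}e^{-it\Delta_{\D^j}}U^j(t)$$
exists in $\dot H^1$. By \cite[Theorem 1.1, Lemmas 3.1 and 3.12]{CKSTT}, a solution in $\R^3$ of energy at most $2E$ satisfies $\|U\|_{L^4L^\infty}\le C(E)\|\nabla U(t)\|_2$ for every $t$. Therefore $S(U^j)\le C(E)\|\nabla U_-^j\|_2^2$. In view of \eqref{sum}, it remains to prove that
\begin{equation}\label{bessel}
\sum_j\|\nabla U^j_-\|_{L^2(\D^j)}^2\le2E .
\end{equation}

\emph{Step 2: the profiles do not feed each other.} Take $\psi^j\in C_0^\infty(\D^j)$ and set
$$\Psi^j_n(t)=e^{i(t-t_n^j)\Delta}\big(h^{-1/2}\psi^j((\cdot-x_n^j)/h)\big).$$
Parts (a), (b), (c) of Theorem \ref{t3} apply in cases (A), (B), (C) respectively. They give
\begin{equation}\label{ext}
\lim_{T\to\infty}\limsup_{n\to\infty}\ \sup\big\{h^{5/2}\|\Delta\Psi^j_n(t)\|_\infty:\ t\in I_n,\ |t-t_n^j|\ge Th^2\big\}=0 .
\end{equation}
For $j\ne k$, the conserved quantity $\la\nabla\Psi_n^j,\nabla\Psi_n^k\ra$ tends to $0$. To see this, evaluate it at time $t_n^k$, and use \eqref{ext} if $|t^j_n-t^k_n|/h^2\to\infty$ and \eqref{conv} otherwise.

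Let $s_n$ be the left endpoint of $I_n$. We claim that
\begin{equation}\label{weak}
\la\nabla u_n(s_n),\nabla\Psi_n^j(s_n)\ra\to\la\nabla U^j_-,\nabla\psi^j\ra .
\end{equation}
If $\tau^j$ is finite, this follows from \eqref{conv}. If $\tau^j=-\infty$, the same pairing at time $t_n^j-Th^2$ tends to $\la\nabla e^{iT\Delta_{\D^j}}U^j(-T),\nabla\psi^j\ra$. By Duhamel's formula and \eqref{tail}, now with $R$ arbitrary, the two pairings differ by at most
$$\Big|\int_{s_n}^{t_n^j-Th^2}\la\nabla F(u_n),\nabla\Psi^j_n\ra\,dt\Big|\le o_R(1)+\|b\|_{L^5_{t,x}}^5\sup_{s_n\le t\le t_n^j-Th^2}\|\Delta\Psi_n^j(t)\|_\infty .$$
Use \eqref{band} and \eqref{ext}, and let $n$, then $T$, then $R$ tend to infinity. This proves \eqref{weak}. Summing over $j$ and using asymptotic orthogonality, we get
$$\Big|\sum_j\la\nabla U^j_-,\nabla\psi^j\ra\Big|^2\le2E\sum_j\|\nabla\psi^j\|_2^2 ,$$
and \eqref{bessel} follows by density.
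\end{proof}

\subsection{Induction on energy}\label{induction}

We run three inductions at once. Let $\sigma(u;I)$ be one of the quantities
$$0,\qquad|I|,\qquad\sup_{t\in I}\|\la x\ra^{-2}u(t)\|_2 .$$
Let $E_c>0$ be the supremum of those $E$ for which there are $\theta,\Lambda>0$ such that
$$E(u)\le E\ \text{ and }\ \sigma(u;I)\le\theta\quad\Longrightarrow\quad S(u;I)\le\Lambda .$$
Theorem \ref{t1} amounts to $E_c=\infty$ for the first choice of $\sigma$. Theorem \ref{t2} follows from $E_c=\infty$ for the other two. (The ``only if'' part is the local decay of linear solutions, a consequence of \eqref{bgt}.) So assume $E_c<\infty$. Then there are solutions $u_n$ on intervals $I_n$ with
\begin{equation}\label{min}
\limsup E(u_n)\le E_c,\qquad\sigma(u_n;I_n)\to0,\qquad S(u_n;I_n)\to\infty .
\end{equation}

The induction hypothesis extends to approximate solutions, as follows.
\begin{itemize}
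\item[($*$)] For $E<E_c$ and $B>0$ there are $\delta,\theta,\Lambda>0$ with this property. Suppose $(i\partial_t+\Delta)\tilde u=F(\tilde u)+G$ on $I$, with $\|\nabla\tilde u\|_{L^\infty L^2}\le B$, $\|\nabla G\|_{L^1L^2}\le\delta$, $\sigma(\tilde u;I)\le\theta$, and $E(\tilde u(t_0))\le E$ for some $t_0\in I$. Then $S(\tilde u;I)\le\Lambda$.
\end{itemize}
Indeed, if this failed, we could apply Lemma \ref{stab} on a subinterval containing $t_0$ where $S(\tilde u)=\Lambda$. For $\Lambda$ large and $\delta,\theta$ small, the nearby exact solution would contradict $E<E_c$.

\begin{lemma}\label{loc}
Assume \eqref{min}, and let $N_n(t)$ maximize $N\mapsto\kappa_N(u_n(t))$. Then $\kappa_{N_n(t)}(u_n(t))\gtrsim1$ on $I_n$ for large $n$, and
$$\sup_{t\in I_n}\ \sum_{N\notin[N_n(t)/R,\,RN_n(t)]}\kappa_N(u_n(t))^2=o_R(1).$$
\end{lemma}

\begin{proof}
Apply \eqref{l4} and \eqref{env} on a subinterval containing $t$ where $S=1$. This gives $1\lesssim\sum_N\kappa_N(u_n(t))^4$, which implies the lower bound.

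Suppose the second claim fails. Along a subsequence, there are then $t_n\in I_n$ and $R_n\to\infty$ for which the sum is bounded below. By the pigeonhole principle there is $L=L_n$ such that $\kappa_L(u_n(t_n))\to0$, while the sums of $\kappa_N(u_n(t_n))^2$ over $N<L$ and over $N>L$ are both bounded below. Write $u=u_n$, $v=P_{\le L}u$ and $w=P_{>L}u$. We have $\kappa_N(w)\lesssim(N/L)\kappa_L(u)$ for $N\le L$, and $\kappa_N(v)\lesssim(L/N)^{1/4}\kappa_L(u)$ for $N\ge L$. Hence $E(v(t_n))$ and $E(w(t_n))$ are at least $2c$, for some $c>0$.

Fix a large $\Lambda_1$, and an interval $J_n\subset I_n$ containing $t_n$ with $S(u;J_n)=\Lambda_1$. By \eqref{kap} and \eqref{env},
\begin{equation}\label{gap}
L\|w\|_2+L^{-1/4}\|A^{5/4}v\|_2\to0\quad\text{uniformly on }J_n .
\end{equation}
Therefore $E(u)=E(v)+E(w)+o(1)$ on $J_n$. Indeed $|\la\nabla v,\nabla w\ra|\lesssim\kappa_L(u)^2$, and since $\|v\|_\infty\lesssim L^{1/2}$,
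$$\int|v|^5|w|+|v||w|^5\lesssim L\|w\|_2+(L\|w\|_2)^{1/2}.$$
Also $\sigma(v;J_n)$ and $\sigma(w;J_n)$ tend to $0$. For the third choice of $\sigma$, this is because $\sigma\to0$ means weak convergence to $0$ in $\dot H^1_0$ along every sequence of times, and the self-adjoint operators $P_{\le L_n}$ converge strongly along subsequences.

The function $v$ solves the quintic equation with the error
$$G=P_{\le L}(F(u)-F(v))-P_{>L}F(v).$$
By Lemma \ref{equiv}, $\|\nabla G\|_2\lesssim\|u\|_\infty^4\kappa_L(u)$, so $\|\nabla G\|_{L^1L^2}\to0$. By Lemma \ref{stab}, $E(v(t))$ is constant on $J_n$ up to $o(1)$. So for large $n$, both $E(v(t))$ and $E(w(t))$ are at most $E_c-c$ on $J_n$. Let $\delta,\theta,\Lambda$ be given by ($*$) for the energy $E_c-c$. They do not depend on $\Lambda_1$, and $S(v;J_n)\le\Lambda$.

The function $w$ solves the quintic equation with the error $F(u)-F(v)-F(w)-G$, and
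$$\|\nabla(F(u)-F(v)-F(w))\|_2\lesssim\|v\|_\infty(\|v\|_\infty+\|w\|_\infty)^3+\|\nabla v\|_{12/5}\|w\|_{48}^4 .$$
By \eqref{str}, $\|w\|_{L^4L^{48}}^4\le C(\Lambda_1)L^{-1/4}$. By Lemma \ref{equiv} and \eqref{gap}, $\|\nabla v\|_{12/5}=o(L^{1/4})$. So the last term tends to $0$ in $L^1(J_n)$. Now split $J_n$ into $O(1+\Lambda/\delta_1^4)$ intervals on which $\|v\|_{L^4L^\infty}\le\delta_1$. On each of them, as long as $S(w)\le\Lambda+1$, the gradient of the error is $O(\delta_1(\Lambda+1))+o(1)$ in $L^1L^2$. This is less than $\delta$ if $\delta_1=\delta_1(\delta,\Lambda)$ is small. By ($*$) and continuity, $S(w)\le\Lambda$ on each interval.

Thus, for large $n$, $S(u;J_n)$ is bounded by a constant independent of $\Lambda_1$. This is a contradiction.
\end{proof}

We can now prove Theorem \ref{t2}. Let $\Lambda_0=\Lambda_0(E_c+1)$, and restrict $u_n$ to a subinterval of $I_n$ on which $S=\Lambda_0$. By Lemma \ref{loc}, this sequence is localized at some $\nu_n$. After extraction, one of the following occurs.
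\begin{itemize}
\item $\nu_n\to\infty$. Then (C) holds.
\item $\nu_n$ is bounded and $\sigma=|I|$. Then (B) holds.
\item $\nu_n$ is bounded and $\sigma$ is the weighted norm. Then $b$ is bounded in $H^2(K)$. By \eqref{tail}, $u_n(s_n)$ is precompact in $H^1(K)$ for any sequence of times $s_n$. As it tends weakly to $0$, (A) holds.
\end{itemize}
Each case contradicts Proposition \ref{one}. Theorem \ref{t2} is proved.

\section{Local smoothing and control of low frequencies outside a star-shaped obstacle}

We turn to Theorem \ref{t1}, for which (C) is not available. We take $\sigma=0$, assume \eqref{min}, and keep $\Lambda_0=\Lambda_0(E_c+1)$.

\subsection{The cost of a nonlinear interaction}

\begin{lemma}\label{cost}
Let $u_n$ be localized at $\nu_n$, with $E(u_n)\le E_c+1$ and $S(u_n;I_n)=\Lambda_0$. If $L_n/\nu_n\to0$, then
$$\liminf_{n\to\infty}\ \nu_n\int_{I_n}\int_\Omega\la x\ra^{-3}|\nabla P_{>L_n}u_n|^2\,dx\,dt>0 .$$
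\end{lemma}

\begin{proof}
Suppose that this quantity tends to $0$ along a subsequence. By case (B) of Proposition \ref{one}, $\nu_n|I_n|\gtrsim1$. Let $\chi\in C_0^\infty(\R^3)$ be nonnegative, and put $e(t)=\int\chi\,(\frac12|\nabla b|^2+\frac16|b|^6)$. Write $\partial_tb=-i(W+G)$, with $W=-\Delta b+F(b)$ and $G=\Pi F(u_n)-F(b)$. Then
$$e'(t)=-\Re\int\nabla\chi\cdot\nabla\bar b\ \partial_tb+\Im\int\chi\overline WG .$$
By Bernstein's inequality, $\|\partial_tb\|_2\lesssim R\nu_n$. Since $W$ is bounded in the dual of $\dot H^1_0$, the last integral is $O(\|\nabla G\|_2)$. So \eqref{tail} gives
$$|e(t)-e(t')|\lesssim R\nu_n|t-t'|+o_R(1).$$
Fix a small $\delta>0$ and a region $K\supset\Omega\cap\operatorname{supp}\chi$. Every $t\in I_n$ lies within $\delta/\nu_n$ of a time $t'\in I_n$ at which $\|\nabla P_{>L_n}u_n\|_{L^2(K)}=o(1)$, uniformly in $t$. Since $\|\nabla P_{\le L_n}u_n\|_{L^\infty L^2}\to0$, we get $e(t')=o_R(1)$. Thus $\sup e\lesssim R\delta+o_R(1)$. Letting $\delta\to0$ and then $R\to\infty$, we see that (A) holds. This contradicts Proposition \ref{one}.
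\end{proof}

From now on we drop the index $n$, which is always taken large. After shrinking $I$, we split it into consecutive intervals $I^1,\dots,I^{k_n}$ with $S(u;I^k)=\Lambda_0$, where $k_n\to\infty$. Let $\nu_k$ be the frequency given by Lemma \ref{loc} at the left endpoint of $I^k$, and let $\nu=\min_k\nu_k$. Any sequence of such intervals is localized at the corresponding frequencies. So Lemma \ref{cost}, by contradiction, provides $c,\rho_0>0$ such that
\begin{equation}\label{gain}
\int_I\int_\Omega\la x\ra^{-3}|\nabla P_{>L}u|^2\,dx\,dt\ge c\sum_k\frac1{\nu_k}\qquad\text{whenever }L\le\rho_0\nu .
\end{equation}

\subsection{Low frequencies over long times}

Let $\eta>0$ be small. By Lemma \ref{loc}, \eqref{kap} and \eqref{env}, there is $R\ge1$ such that
\begin{equation}\label{small}
\|\nabla P_{\le M}u(t)\|_2+M\|P_{>M}u(t)\|_2\le\eta\qquad\text{for }t\in I^k,\ M\le\nu_k/R .
\end{equation}
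Let $\mathcal G_M$ be the union of the $I^k$ with $\nu_k\ge RM$, and let $j_M$ be the number of the other intervals. Then $j_M\le\beta M^{9/8}$, where $\beta=\sum_k(R/\nu_k)^{9/8}$. Define
\begin{gather*}
Y_M=\int_{\mathcal G_M}\|P_{\le M}u\|_\infty^4\,dt,\qquad D_M=\int_{\mathcal G_M}\|\nabla P_{\le M}F(u)\|_2\,dt,\\
Z_M=\int_I\Big(M^{5/2}\|P_{>M}u\|_5^5+M^{5/4}\|P_{>M}u\|_{60/7}^5\Big)dt,\qquad\eps=\frac1n+\inf_{t\in I}\|\nabla P_{\le\nu}u(t)\|_2 .
\end{gather*}

\begin{lemma}\label{long}
If $\eta$ is small enough, then $Y_M+D_M+Z_M\lesssim\eps^4+\beta M^{9/8}$ for every $M$.
\end{lemma}

\begin{proof}
Implicit constants below do not depend on $\eta$, $R$ or $n$. Let $v=P_{\le M}u$ and $w=P_{>M}u$. We have $|F(u)-F(v)|\lesssim|v|^4|w|+|w|^5$. So Bernstein's inequality gives
$$\|\nabla P_{\le M}F(u)\|_2\lesssim\|v\|_\infty^4\big(\|\nabla v\|_2+M\|w\|_2\big)+M^{5/2}\|w\|_5^5 .$$
By \eqref{small}, it follows that $D_M\lesssim\eta Y_M+Z_M$.

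The set $\mathcal G_M$ has at most $j_M+1$ components. If $j_M\ge1$ or $D_M\ge\eta$, cut it into $O(j_M+D_M/\eta)$ intervals, each contributing at most $\eta$ to $D_M$. On each of these, apply \eqref{str} and \eqref{l4} with data and source of size $\eta$. Otherwise $\mathcal G_M=I$ and $D_M<\eta$. We then apply these estimates once, with data and source of total size at most $\eps+D_M$. Finally, each of the $j_M$ intervals outside $\mathcal G_M$ contributes $O(1)$ to the second quantity below. In all cases,
\begin{align*}
Y_M&\lesssim\eps^4+j_M+\eta^3D_M,\\
\int_I\Big(M^{5/2}\|P_Mu\|_5^5+M^{5/4}\|P_Mu\|_{60/7}^5\Big)dt&\lesssim\eps^4+j_M+\eta^4D_M .
\end{align*}
For small $\eta$ we deduce $Y_M+D_M\lesssim\eps^4+j_M+Z_M$. Summing over frequencies,
$$Z_M^{1/5}\lesssim\sum_{N>M}(M/N)^{1/4}\big(\eps^4+\beta N^{9/8}+\eta^4Z_N\big)^{1/5}.$$
The number $\Gamma=\sup_MZ_M/(\eps^4+\beta M^{9/8})$ is finite, because $Z_M\lesssim k_n$ by \eqref{str} and $\eps>0$. Since $9/40<1/4$, we obtain $\Gamma\lesssim1+\eta^4\Gamma$, and the lemma follows.
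\end{proof}

We now fix $\eta$ and $R$.

\subsection{The virial identity and the mass}

Let $L=\rho\nu$, where $\rho\le\min(\rho_0,1/R)$ is dyadic and independent of $n$. Then $\mathcal G_L=I$. Put $v=P_{\le L}u$ and $w=P_{>L}u$, so that
$$(i\partial_t+\Delta)w=\mathcal N:=F(u)-P_{\le L}F(u),\qquad\|w\|_2\lesssim1/L .$$
Let $a=\la x\ra$ and $Q=2\Im\int\bar w\,\nabla a\cdot\nabla w$. Then $|Q|\lesssim1/L$. The classical virial identity on a domain (see \cite[Section 5]{PV}) reads
\begin{multline*}
Q'=4\int\operatorname{Hess}a\,(\nabla w,\nabla\bar w)-\int|w|^2\Delta^2a+2\int_{\partial\Omega}\partial_\n a\,|\partial_\n w|^2\\
+2\Re\int\mathcal N\,(2\nabla a\cdot\nabla\bar w+\bar w\Delta a).
\end{multline*}
Here $\operatorname{Hess}a\ge\la x\ra^{-3}$, $\Delta^2a=-15\la x\ra^{-7}$ and $0<\Delta a\lesssim1/|x|$. Moreover $\partial_\n a\ge0$, since $\Theta$ is star-shaped.

Consider the last integral. After an integration by parts and Hardy's inequality, $P_{\le L}F(u)$ contributes $O(L^{-1}\|\nabla P_{\le L}F(u)\|_2)$. Writing $\nabla w=\nabla u-\nabla v$, we see that $F(u)$ contributes
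$$\int\Delta a\,\Big(2\Re F(u)\bar w-\tfrac23\big(|u|^6-|v|^6\big)\Big)-4\Re\int(F(u)-F(v))\,\nabla a\cdot\nabla\bar v .$$
The first bracket equals $\frac43|w|^6+O(|v|^5|w|+|v||w|^5)$, so it is at least $-C|v|^5|w|$. By Hardy's inequality, $\int\Delta a\,|v|^5|w|\lesssim L^{-1}\|v\|_\infty^4$. By Lemma \ref{equiv}, the second integral is bounded by a constant times
$$\|v\|_\infty^4\|\nabla v\|_2\|w\|_2+\|\nabla v\|_{12/5}\|w\|_{60/7}^5\lesssim L^{-1}\big(\|v\|_\infty^4+L^{5/4}\|w\|_{60/7}^5\big).$$
Integrate over $I$, and use \eqref{gain} and Lemma \ref{long}:
$$\sum_k\frac1{\nu_k}\lesssim\frac{1+Y_L+D_L+Z_L}L\lesssim\frac1L+\beta L^{1/8}\le\frac1{\rho\nu}+R^{9/8}\rho^{1/8}\sum_k\frac1{\nu_k}.$$
For $\rho$ small the last term is absorbed. Therefore
\begin{equation}\label{count}
\sum_k\frac\nu{\nu_k}\lesssim1,\qquad\text{and hence}\qquad\beta\nu^{9/8}\lesssim1 .
\end{equation}

Since $k_n\to\infty$, \eqref{count} forces $\max_k\nu_k/\nu\to\infty$. We rule this out using the mass. Let $\rho$ again be an arbitrary small dyadic number; the constants below do not depend on it. At a time $t_*$ in the interval of highest frequency, Lemma \ref{loc} gives $\|\nabla P_{\le\nu}u(t_*)\|_2\to0$ and $\nu\|w(t_*)\|_2\to0$. In particular $\eps\to0$. By Lemma \ref{long}, \eqref{count} and Duhamel's formula,
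$$Y_L+D_L+Z_L+\|\nabla v\|_{L^\infty L^2}\lesssim\rho^{9/8}+o(1).$$
We have $\partial_t\|w\|_2^2=2\Im\int\mathcal N\bar w$, and $F(u)=F(v)+F(w)+O(|v|^4|w|+|v||w|^4)$. Also $\|A^{-1}w\|_2\le L^{-1}\|w\|_2$. Hence
$$\big|\partial_t\|w\|_2^2\big|\lesssim L^{-1}\|w\|_2\big(\|v\|_\infty^4+\|\nabla P_{\le L}F(u)\|_2\big)+L^{1/2}\|\nabla v\|_2\|w\|_5^5 .$$
Let $m=\nu\sup_I\|w\|_2$, which is $O(1/\rho)$. Integrating from $t_*$, we find
$$m^2\lesssim m\rho^{-1}\rho^{9/8}+\rho^{-2}\rho^{9/4}+o(1),\qquad\text{that is,}\qquad m\lesssim\rho^{1/8}+o(1).$$
On the other hand, at the left endpoint of an interval with $\nu_k=\nu$, Lemma \ref{loc} gives
$$1\lesssim\kappa_\nu(u)\le\nu\|w\|_2+\nu^{-1/4}\|A^{5/4}v\|_2\lesssim m+\rho^{1/4}.$$
For small $\rho$ and large $n$ these two bounds are incompatible. Hence $E_c=\infty$, and Theorem \ref{t1} is proved.

\begin{rem}
Star-shapedness was used only through $\partial_\n a\ge0$. The proof applies unchanged to a non-trapping obstacle for which this holds with $a$ a finite sum of translates of $\la x\ra$.
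\end{rem}

\subsection{Below the cubic power}\label{sub}

We finally prove Theorem \ref{t4} for $7/3\le p<3$. Let $f(u)=|u|^{p-1}u$. A contraction argument in $C_tH^1_0\cap L^4L^\infty$, together with the conservation laws, gives a global solution with $f(u)\in L^1_{loc}(\R;H^1_0)$. The a priori bounds of \cite[Section 2.2]{PV} state that
\begin{equation}\label{pv}
u\in L^2(\R;H^1(K))\ \text{ for every }K,\qquad u\in L^4(\R\times\Omega).
\end{equation}
Take cut-offs $\chi_0,\chi\in C_0^\infty(\R^3;[0,1])$, with $\chi_0=1$ near $\Theta$ and $\chi=1$ near $\operatorname{supp}\chi_0$. Put $v=(1-\chi_0)u$ and, on $I=[T,T']$,
$$\mathcal X=\|u\|_{L^{2(p-1)}L^\infty}+\|u\|_{L^5L^5}+\|v\|_{L^{10/3}W^{1,10/3}} .$$
Since $2<2(p-1)<4$, estimates \eqref{bgt} and \eqref{bss} bound these norms for linear solutions with $H^1_0$ data. By duality for the $H^1$ inner product, \eqref{bgt} also gives
$$\Big\|\int e^{-is\Delta}G(s)\,ds\Big\|_{H^1_0}\lesssim\|G\|_{L^{10/7}W^{1,10/7}}$$
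for $G$ supported in $\operatorname{supp}(1-\chi)$. By the Christ--Kiselev lemma \cite{CK} and H\"older's inequality, with $r=5(p-1)/2$,
\begin{equation}\label{boot}
\begin{aligned}
\mathcal X&\lesssim1+\|\chi f(u)\|_{L^1H^1}+\|(1-\chi)f(u)\|_{L^{10/7}W^{1,10/7}}\\
&\lesssim1+\|u\|_{L^2H^1(K)}\,\mathcal X^{p-1}+\|v\|_{L^r_{t,x}}^{p-1}\,\mathcal X .
\end{aligned}
\end{equation}

If $p>7/3$, then $10/3<r<5$. We interpolate the $L^r$ norm between $L^4$, which is small for large $T$ by \eqref{pv}, and either $L^{10/3}$ or $L^5$, which are controlled by $\mathcal X$.

If $p=7/3$, then $r=10/3$. In this case $v$ solves the mass critical equation in $\R^3$ with the error
$$-[\Delta,\chi_0]u+\big((1-\chi_0)-(1-\chi_0)^p\big)f(u).$$
This error has compact support in $x$. By \eqref{pv}, its norm in $L^2([T,\infty);L^{6/5})$ tends to $0$ as $T\to\infty$. Dodson's theorem \cite{Do} bounds the $L^{10/3}_{t,x}$ norm of exact solutions in terms of their mass. The stability theorem \cite[Theorem 3.7]{KV}, applied on intervals where $\|v\|_{L^{10/3}_{t,x}}$ would exceed this bound by a fixed amount, then gives $v\in L^{10/3}([T,\infty)\times\R^3)$ for large $T$.

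In both cases \eqref{boot} becomes $\mathcal X\lesssim1+\delta(T)(1+\mathcal X)^p$, with $\delta(T)\to0$ as $T\to\infty$. By continuity in $T'$, $\mathcal X$ is finite on $[T,\infty)$ for large $T$. Then so are both norms of $f(u)$ in \eqref{boot}, and $e^{-it\Delta}u(t)$ converges in $H^1_0$. Negative times are symmetric, and Theorem \ref{t4} is proved.

\end{document}
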